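\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{xcolor,mdframed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newenvironment{result}{\begin{mdframed}[backgroundcolor=gray!10]}{\end{mdframed}}
\newenvironment{algbox}{\begin{mdframed}}{\end{mdframed}}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\hx}{\widehat{x}}
\newcommand{\Step}{\textnormal{\textsf{Step}}}
\newcommand{\Est}{\textnormal{\textsf{EstimateLoads}}}
\newcommand{\Stitch}{\textnormal{\textsf{Stitch}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\flow}{flow}
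\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\size}{size}

\title{Massively Parallel Algorithms for PageRank and Random Walks\\ in Directed Graphs: Closing the Quadratic Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many rounds of \emph{massively parallel computation (MPC)} does PageRank require when no machine can store even one word per vertex? For a directed graph with $n$ vertices, $m$ edges and jump probability $\eps$, the best known bound is $\Ot(\log^2\log n+\log^2(1/\eps))$ rounds, due to {\L}\k{a}cki, Mitrovi\'c, Onak and Sankowski (STOC 2020). This is the square of the bound for undirected graphs. The same gap appears in the underlying problem of sampling independent random walks.

\smallskip
We close both gaps. We approximate every PageRank value of a directed graph within a factor $1\pm\alpha$ in $O(\log\log n+\log(1/\eps))$ rounds, with $n^{\delta}$ memory per machine and $O(m)+n^{1+o(1)}/(\eps\alpha)^2$ memory in total. We also sample $k$ independent walks of length $\ell$, from arbitrary start vertices, in $O(\log\ell)$ rounds with total memory $O(m)+\Ot(k\ell+(n\ell)^{1+\gamma})$. Here $\delta,\gamma>0$ are arbitrary constants. Both round bounds are optimal under the one-versus-two-cycles conjecture.

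\smallskip
With $n/\polylog(n)$ memory per machine and $\eps,\alpha\ge 1/\polylog(n)$, our method takes a constant number of rounds. In particular, PageRank can be approximated in $O(1)$ rounds of the Congested Clique.
\end{abstract}

\section{Introduction}

PageRank~\cite{BP98} is among the standard workloads of large-scale graph processing systems. It is the stationary distribution of a surfer who jumps to a uniformly random vertex with probability $\eps$, and otherwise follows a random outgoing edge. Power iteration approximates it in $O(\eps^{-1}\log n)$ rounds of communication, one for each step of a sufficiently long random walk. The natural way to save rounds is to double the length of the walks in every round.

Doubling is easy if the walks may be correlated, but accurate estimates call for independence. Assadi, Sun and Weinstein~\cite{ASW19}, as a tool for graph connectivity, studied independent walks of length $\ell$ in $O(\log\ell)$ rounds on \emph{regular} graphs. They unroll the graph into layers and let each node of each layer choose one random outgoing edge. Paths that share no node use disjoint random choices, and regularity keeps the expected number of collisions small. {\L}\k{a}cki, Mitrovi\'c, Onak and Sankowski~\cite{LMOS20} obtained $O(\log\ell)$ rounds on all \emph{undirected} graphs, where the degrees predict how many walks will pass through each vertex. This gave undirected PageRank in $O(\log\log n+\log(1/\eps))$ rounds.

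PageRank, however, was designed for directed graphs. There a vertex of small degree may receive a constant fraction of all walks, and finding such vertices is essentially the problem we are trying to solve. The main result of~\cite{LMOS20} escapes this circularity by gradually deforming an undirected walk into the directed one, sampling new walks after each change. It computes PageRank in $\Ot(\log^2\log n+\log^2(1/\eps))$ rounds, and samples walks in $\Ot(\log^2\log n+\log^2\ell)$ rounds. Its total memory is $\Ot(m+n^{1+o(1)})$ times a polynomial in the remaining parameters. The same paper proves a conditional lower bound of $\Omega(\log\log n)$ rounds for walks of polylogarithmic length. To our knowledge, the quadratic gap has remained open:

\begin{quote}
\emph{With strongly sublinear memory per machine and almost linear total memory, can PageRank and independent random walks be computed as quickly in directed graphs as in undirected graphs?}
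\end{quote}

We show that they can. Our starting point is the collision argument of~\cite{ASW19}. We use it in the part of an arbitrary directed graph that is not yet known to be congested.

\paragraph{Massively Parallel Computation Model.}
In the MPC model~\cite{KSV10,GSZ11,BKS13}, the input is divided arbitrarily among machines with $s$ words of $O(\log n)$ bits each. A round consists of local computation followed by an exchange of messages, in which each machine sends and receives at most $s$ words. The total memory is $s$ times the number of machines, and the output may be left distributed. Except in Section~\ref{sec:mild}, we take $s=n^\delta$ for an arbitrary constant $\delta\in(0,1)$.

\subsection{Our Results and Techniques}

The input is a directed graph with $n$ vertices and $m$ edges, which may carry positive integer weights. The weights and the parameters $k,\ell,1/\eps,1/\alpha$ below are at most $\poly(n)$. In our bounds, $\Ot(\cdot)$ hides $\polylog(n)$ factors.

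\begin{result}
\begin{theorem}[\textbf{Main Result}]\label{thm:pagerank}
Let $\eps,\alpha\in(0,1/2]$ and let $r\ge1$ be an integer. There is an MPC algorithm that, with high probability, approximates every PageRank value of a directed graph within a factor $1\pm\alpha$. It uses $n^\delta$ memory per machine,
\[
O(\log\log n+\log(1/\eps)+r)\ \text{rounds},\quad\text{and}\quad O(m)+\Ot\Big(\frac{n^{1+1/r}}{\eps^2\alpha^2}\Big)\ \text{total memory}.
\]
In particular, $O(\log\log n+\log(1/\eps))$ rounds suffice with total memory $O(m)+n^{1+o(1)}/(\eps\alpha)^2$.
\end{theorem}
\end{result}

The same method produces the walks themselves. Their start vertices are arbitrary; for instance, they may all be equal.

\begin{theorem}\label{thm:walks}
Given a directed graph, a list of $k$ vertices and a length $\ell\ge2$, one can sample $k$ independent random walks of length $\ell$ from these vertices, up to total variation distance $1/\poly(n)$, with $n^\delta$ memory per machine and either
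\begin{enumerate}
\item[(i)] $O(\log\ell+r)$ rounds and total memory $O(m)+\Ot(k\ell+n^{1+1/r}\ell^2)$, for any integer $r\ge1$; or
\item[(ii)] $O(\log\ell)$ rounds and total memory $O(m)+\Ot(k\ell+(n\ell)^{1+\gamma})$, for any constant $\gamma>0$.
\end{enumerate}
\end{theorem}

Note that $k\ell$ is the size of the output. In the PageRank algorithm, the only source of the logarithmic terms is one instance of pointer chasing. On larger machines this cost disappears.

\begin{theorem}\label{thm:mild}
Let $\eps,\alpha\ge1/\polylog(n)$ and let $\gamma>0$ be constant. The approximation in Theorem~\ref{thm:pagerank} can be computed in $O(1)$ MPC rounds with $n/\polylog(n)$ memory per machine and $O(m+n^{1+\gamma})$ total memory. It can also be computed in $O(1)$ rounds of the Congested Clique with $O(\log n)$-bit messages.
\end{theorem}

On machines of memory $n^\delta$, the logarithmic terms are necessary under the standard hardness assumption of the model, which we recall in Section~\ref{sec:lower}.

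\begin{theorem}\label{thm:lower}
Assume the one-versus-two-cycles conjecture. No MPC algorithm with $n^\delta$ memory per machine and polynomial total memory approximates all PageRank values within a factor $2$ in $o(\log\log n+\log(1/\eps))$ rounds, for any $\eps=\eps(n)\in[n^{-1/2},1/2]$. No such algorithm samples a walk of length $\ell$ in $o(\log\ell)$ rounds.
\end{theorem}

\paragraph{Techniques.}
The central task is to estimate the \emph{load} of each vertex at each time, that is, the expected number of walks located there. We find the loads from the largest to the smallest in $O(r)$ phases, gaining a factor $n^{1/r}$ in resolution per phase. Learning loads gradually is also the approach of~\cite{LMOS20} and of Kapralov, Lattanzi, Nouri and Tardos~\cite{KLNT21}. In those algorithms each phase builds new walks by doubling, so the number of phases is \emph{multiplied} by $\log\ell$.

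Our phases take $O(1)$ rounds each, so the two costs \emph{add}. We do all the doubling needed for estimation in advance, on random forests that do not depend on the loads. A phase cuts these forests at the nodes already known to be heavy, and restarts the walks from those nodes according to their estimated loads. All remaining nodes have small load. This bound takes the place of regularity in the collision argument of~\cite{ASW19}, and it controls the variance of the new estimates.

\begin{remark}
Our optimality claim concerns rounds and is conditional. As in~\cite{LMOS20}, the total memory contains a factor $n^{o(1)}$. To make this factor polylogarithmic, Theorem~\ref{thm:pagerank} needs $r=\Omega(\log n/\log\log n)$. We do not know whether this is necessary.
\end{remark}

\subsection{Further Related Work}

Building long walks from precomputed short ones goes back at least to the streaming algorithm of Das Sarma, Gollapudi and Panigrahy~\cite{DGP11} and the MapReduce algorithm of Bahmani, Chakrabarti and Xin~\cite{BCX11}. The algorithm of~\cite{KLNT21} samples $k$ walks from a given vertex of an undirected graph in $O(\log\ell\cdot\log_\lambda k)$ rounds, where $\lambda$ is a factor in the memory. For $k=n^{\Omega(1)}$, Theorem~\ref{thm:walks}(i) turns this product into a sum and allows directed graphs. Our last step, which converts load estimates into walks, is a variant of the budgeted stitching of~\cite{LMOS20,KLNT21}.

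For distributed PageRank, see Das Sarma, Molla, Pandurangan and Upfal~\cite{DMPU15}. In the Congested Clique, the best earlier bound we know for constant $\eps$ is $O(\log\log n)$ rounds; see Luo~\cite{Luo19}, who allows messages of polylogarithmic size.

Decomposing a walk at its last visit to a set is classical, and Jeh and Widom~\cite{JW03} used it for personalized PageRank with a set of hubs. Fogaras and R\'acz~\cite{FR05} stored coalescing walks as trees for similarity search. The tree computations in Section~\ref{sec:forests} are standard; see~\cite{TV85}, and~\cite{ASSWZ18} for the MPC model.

\section{Preliminaries}

\paragraph{Notation.}
Let $V$ be the vertex set and $P$ the transition matrix of the walk that chooses an outgoing edge with probability proportional to its weight. We assume that every vertex has an outgoing edge, adding self-loops if needed, and that parallel edges have been merged. Vectors are row vectors, and $\ones$ is the all-ones vector. The PageRank vector is
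\begin{equation}\label{eq:pagerank}
\pi=\frac{\eps}{n}\sum_{t\ge0}(1-\eps)^t\,\ones P^t .
\end{equation}
The term $t=0$ shows that $\pi(v)\ge\eps/n$. High probability means probability $1-n^{-c}$ for any desired constant $c$. An algorithm that is about to exceed its stated memory stops and reports failure.

\paragraph{Basic MPC operations.}
Sorting, prefix sums and batched predecessor search on $\poly(n)$ records take $O(1)$ rounds and linear total memory, with high probability~\cite{GSZ11}. They let us look up records by key and sum values by key. They also let us make a prescribed number of copies of each record: compute prefix sums of the multiplicities, and let each output position search for its record.

\paragraph{Access to the graph.}
Our algorithms read the graph only through a procedure \Step. Given a list of vertices, possibly with repetitions, it returns an independent sample from $P(v,\cdot)$ for each entry $v$. To implement it, sort the edges by tail and compute prefix sums of their weights. Each request then draws a random integer in the range belonging to its vertex, and searches for it. One call takes $O(1)$ rounds and memory linear in $m$ plus the number of requests.

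\subsection{Layers, Loads and Forests}

A \emph{node} is a pair $(v,t)\in V\times\{0,\dots,\ell\}$, and \emph{layer} $t$ consists of the nodes with second coordinate $t$. The walk on nodes moves from $(v,t)$ to $(v',t+1)$ with probability $P(v,v')$. A \emph{source vector} $a\in\mathbb{Z}_{\ge0}^V$ specifies how many walks start at each vertex.

\begin{definition}[Load]
The load of a node under $a$ is $x(v,t):=(aP^t)(v)$. A vector $\hx$ is an \emph{$\alpha$-estimate} for $a$ if $|\hx(u)-x(u)|\le\alpha\max\{x(u),1\}$ for every node $u$.
\end{definition}

The next object is the sampled layered graph of~\cite{ASW19}, with a single copy of each vertex per layer.

\begin{definition}[Sampled Forest]
In a sampled forest, each node $(v,t)$ with $t<\ell$ independently chooses a \emph{parent} $(v',t+1)$ with $v'\sim P(v,\cdot)$. The nodes of layer $\ell$ are the roots.
\end{definition}

The path from a fixed node to its root is a random walk. Two such paths coincide from their first common node onward.

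\section{Technical Overview of Our Algorithm}

The algorithm has three steps. The first two suffice for PageRank.

\paragraph{\underline{Step 1: Indexing forests.}}
Put mass $a(v)$ on each node $(v,0)$ and send it along the parent pointers of a sampled forest. The mass passing through a node is an unbiased estimate of its load. We sample many forests and number each one in preorder, in $O(\log\ell)$ rounds. Afterwards we can evaluate such flows in $O(1)$ rounds, for any placement of the mass and any set of absorbing nodes (Lemma~\ref{lem:index}).

\paragraph{\underline{Step 2: Estimating loads.}}
The estimate above can have a large variance. If half of all walks pass through one node, then they continue along a single path of the forest, whereas independent walks might spread over the whole graph. A collision count shows that nodes of large load are the only obstacle. If all loads are $O(w)$, the variance at a node $u$ is $O(\ell w\,x(u))$. Thus about $\ell\lambda$ forests give good relative estimates of all loads above $w/\lambda$.

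Suppose that we already know the loads above $w$, and call those nodes heavy. Let each heavy node absorb whatever reaches it. Let it also emit its own estimated load, in small portions that take independent first steps. In expectation this nearly reproduces the load of every light node, and collisions now occur only at light nodes. The variance bound therefore applies, and we can lower $w$ by a factor $\lambda$ (Lemma~\ref{lem:loads}).

No heavy node waits for the mass that flows into it, so all layers are handled at once. For the same reason, errors accumulate over the phases but not over the layers.

\paragraph{\underline{Step 3: Stitching walks.}}
Once the loads are known, we can give each node enough copies for all the walks that will need it. A single run of doubling then builds the walks without using any copy twice (Lemma~\ref{lem:stitch}).

\section{Step 1: Indexing Forests}\label{sec:forests}

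Let $F$ be a sampled forest, $H$ a set of nodes, and $\mu$ a nonnegative function on nodes. For $u\notin H$, define
\[
\flow_F(H,\mu)(u):=\sum_y\mu(y),
\]
where $y$ ranges over the descendants of $u$, including $u$, whose path to $u$ has no node in $H$.

\begin{result}
\begin{lemma}\label{lem:index}
A collection of $\poly(n)$ sampled forests can be preprocessed in $O(\log\ell)$ rounds so that the following query takes $O(1)$ rounds: given a set $H$ and a function $\mu_F$ for each forest $F$, compute $\flow_F(H,\mu_F)(u)$ for all $F$ and all $u\notin H$. The memory is $\Ot(n\ell)$ per forest, for values of $\polylog(n)$ bits.
\end{lemma}
\end{result}

\begin{proof}
We treat all forests in parallel, so consider one of them.

\emph{Preprocessing.} By pointer doubling, each node finds its ancestor at distance $2^j$, if it exists, for every $j\le\log_2\ell$. Let $\size_j(u)$ count the descendants of $u$ at distance less than $2^j$. Then $\size_0(u)=1$, and $\size_{j+1}(u)$ is $\size_j(u)$ plus the sum of $\size_j(y)$ over the descendants $y$ at distance exactly $2^j$. This gives all subtree sizes $\size(u)$ in $O(\log\ell)$ rounds.

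Order siblings by name, regarding the roots as siblings. The \emph{offset} of a node is one plus the total size of its earlier siblings; sorting and prefix sums give all offsets. The preorder number $\pre(u)$ is the sum of the offsets on the path from $u$ to its root, which we compute by doubling again. The descendants of $u$ are exactly the nodes whose numbers lie in
\[
I(u):=[\pre(u),\ \pre(u)+\size(u)-1].
\]

\emph{Query.} Let $c(y)$ be the number of ancestors of $y$ in $H$, counting $y$ itself. This is the number of intervals $I(h)$, $h\in H$, that contain $\pre(y)$. To compute it, put $+1$ at the start of each such interval and $-1$ just after its end, and take prefix sums.

Let $u\notin H$ and let $y$ be a descendant of $u$. The path from $y$ to $u$ avoids $H$ if and only if $c(y)=c(u)$. Hence, after we sort the nodes by $(c(y),\pre(y))$, the nodes contributing to $u$ form a contiguous range, namely those with keys in $\{c(u)\}\times I(u)$. Prefix sums of $\mu$ in this order and two searches per node give all the answers.
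\end{proof}

\section{Step 2: Estimating Loads}\label{sec:loads}

This section contains the main part of the argument.

\begin{result}
\begin{lemma}\label{lem:loads}
Let $a$ be a source vector with $\|a\|_1=k\ge1$, let $\alpha\in(0,1/2]$, and let $r\ge1$ be an integer. With high probability, an $\alpha$-estimate for $a$ can be computed with total memory
\[
O(m)+\Ot\big((k\ell+n^{1+1/r}\ell^2)/\alpha^2\big).
\]
The algorithm runs the preprocessing of Lemma~\ref{lem:index} once. Apart from that, it takes $O(r)$ rounds, including $O(r)$ calls to \Step.
\end{lemma}
\end{result}

We use the following parameters:
\begin{align*}
\lambda&:=\lceil n^{1/r}\rceil &&\text{(gain in resolution per phase)},\\
R&:=\max\{1,\lceil\log_\lambda k\rceil\} &&\text{(number of phases)},\\
w_i&:=\lambda^{R-i} &&\text{(resolution after phase $i$)},\\
\eta&:=\alpha/R &&\text{(error added per phase)},\\
Q&:=\lceil 88\,\ell\lambda/\eta^2\rceil &&\text{(forests per group)}.
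\end{align*}
Each phase uses $J=\Theta(\log n)$ groups, with $J$ odd. Since $k\le\poly(n)$ and $\lambda\ge2$, we have $R=O(\min\{r,\log n\})$. Also $w_0\ge k$ and $w_R=1$.

\begin{algbox}
$\Est(a,\ell,\alpha,r)$. \textbf{Output:} an $\alpha$-estimate for $a$.
\begin{enumerate}
\item Draw $RJQ$ independent sampled forests and preprocess them. Reserve $J$ groups of $Q$ forests for each phase.
\item Set $\hx_0(v,0):=a(v)$, and set $\hx_0:=0$ on all other layers.
\item For $i=1,\dots,R$, with $w:=w_{i-1}$:
\begin{enumerate}
\item Let $H$ consist of layer $0$ and all nodes $u$ with $\hx_{i-1}(u)\ge2w$. Call these nodes \emph{heavy} and the others \emph{light}.
\item For each forest $F$ of this phase and each heavy node $h$ outside layer $\ell$, \textbf{in parallel}, split the mass $\hx_{i-1}(h)$ into \emph{tokens} of weight $\ell w$ and at most one token of smaller weight.
\item Move every token to the next layer by its own independent random step, using \Step. Let $\mu_F(y)$ be the total weight of the tokens of $F$ that land on $y$.
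\item Compute $Z_F:=\flow_F(H,\mu_F)$ for each forest of this phase.
\item For light $u$, let $\hx_i(u)$ be the median of the $J$ group averages of $Z_F(u)$. For heavy $u$, let $\hx_i(u):=\hx_{i-1}(u)$.
\end{enumerate}
\item Return $\hx_R$.
\end{enumerate}
\end{algbox}

We will show that, with high probability, after each phase $i\ge1$,
\begin{equation}\label{eq:invariant}
|\hx_i(u)-x(u)|\le i\eta\cdot\max\{x(u),w_i\}\qquad\text{for all nodes }u.
\end{equation}

\subsection*{Analysis of One Phase}

Fix a phase $i$ and condition on all earlier phases. If $i>1$, assume that~\eqref{eq:invariant} holds for $i-1$. The set $H$ and the token weights are now fixed. The forests of phase $i$ have played no role in the earlier estimates, so they are still independent sampled forests. Put $\rho:=(i-1)\eta\le1/2$.

\begin{claim}\label{clm:classes}
Every heavy node $h$ satisfies $|\hx_{i-1}(h)-x(h)|\le\rho\,x(h)$. Every light node $u$ satisfies $x(u)\le4w$.
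\end{claim}
\begin{proof}
The estimates on layer $0$ are always exact. In the first phase there are no other heavy nodes, and every load is at most $k\le w$.

Let $i>1$. A node of load less than $w$ has estimate less than $w+\rho w<2w$. Hence a heavy node outside layer $0$ has load at least $w$, and~\eqref{eq:invariant} gives the first assertion. If a light node $u$ has $x(u)\ge w$, then $(1-\rho)x(u)\le\hx_{i-1}(u)<2w$, which gives the second.
\end{proof}

Fix a forest $F$ of this phase. Imagine that each token, after its first step, follows the parent pointers of $F$ until it lands on a heavy node or reaches a root. We say that it \emph{visits} the light nodes on this trajectory. Then $Z_F(u)$ is the total weight of the tokens that visit $u$.

For a node $y$ and a light node $u$, let $q(y,u)$ be the probability that a walk from $y$ reaches $u$ and that all its nodes after $y$, up to $u$, are light. In particular $q(u,u)=1$. A token from $h$ visits $u$ with probability $q(h,u)$, so
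\begin{equation}\label{eq:mean}
z(u):=\Ex[Z_F(u)]=\sum_{h\in H}\hx_{i-1}(h)\,q(h,u).
\end{equation}

\begin{claim}\label{clm:mean}
Every light node $u$ satisfies $|z(u)-x(u)|\le\rho\,x(u)$. In particular, $z(u)\le\frac32x(u)\le6w$.
\end{claim}
\begin{proof}
Since layer $0$ is heavy, each walk from layer $0$ to $u$ has a unique last heavy node. Decomposing at that node and using the Markov property gives
\[
x(u)=\sum_{h\in H}x(h)\,q(h,u).
\]
Compare this with~\eqref{eq:mean} term by term, using Claim~\ref{clm:classes}.
\end{proof}

Next comes the collision bound. It rests on the observation of~\cite{ASW19} that disjoint paths in a sampled layered graph depend on different random choices.

\begin{lemma}[Collision Lemma]\label{lem:collision}
Every light node $u$ satisfies $\Ex[Z_F(u)^2]\le11\,\ell w\,x(u)$.
\end{lemma}
\begin{proof}
For a token $\tau$, let $\omega_\tau\le\ell w$ be its weight, and let $p_\tau(y)$ be the probability that it visits the light node $y$. Thus $z(y)=\sum_\tau\omega_\tau p_\tau(y)$.

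Suppose that two distinct tokens $\tau,\tau'$ both visit $u$, and let $y$ be the first light node that both visit. Their trajectories up to $u$ consist of three paths: one from the origin of $\tau$ to $y$, one from the origin of $\tau'$ to $y$, and a common path from $y$ to $u$. The first two paths have disjoint interiors. Their first edges are chosen by the tokens' own steps, even if the two origins are equal. Every other edge of the three paths is the parent pointer of a light node, and these nodes are all different. The probability of a given triple of paths is therefore the product of the transition probabilities on all three. Summing over triples, and then dropping the disjointness requirement, gives
\[
\Pr(\tau\text{ and }\tau'\text{ both visit }u)\le\sum_{y\notin H}p_\tau(y)\,p_{\tau'}(y)\,q(y,u).
\]
Multiply by $\omega_\tau\omega_{\tau'}$, sum over ordered pairs, and add the diagonal terms. Since $z(y)\le6w$ for light $y$,
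\[
\Ex[Z_F(u)^2]\le\sum_\tau\omega_\tau^2\,p_\tau(u)+\sum_{y\notin H}z(y)^2q(y,u)
\le\ell w\,z(u)+6w\sum_{y\notin H}z(y)\,q(y,u).
\]
Restrict the last sum to one layer $t\in\{1,\dots,\ell\}$. It then equals the expected weight of the tokens that visit a light node of layer $t$ and continue from there to $u$. This is at most $z(u)$. So $\Ex[Z_F(u)^2]\le7\ell w\,z(u)$, and the lemma follows from $z(u)\le\frac32x(u)$.
\end{proof}

\subsection*{Proof of Lemma~\ref{lem:loads}}

\begin{proof}
\emph{Correctness.} We prove~\eqref{eq:invariant} by induction on $i$. For heavy nodes it follows from Claim~\ref{clm:classes}. Let $u$ be light. By Lemma~\ref{lem:collision} and $w=\lambda w_i$, the average of $Z_F(u)$ over one group has variance at most
\[
\frac{11\,\ell\lambda w_i\,x(u)}{Q}\le\frac{\eta^2w_i\,x(u)}{8}\le\frac{\eta^2\max\{x(u),w_i\}^2}{8}.
\]
By Chebyshev's inequality, this average is within $\eta\max\{x(u),w_i\}$ of $z(u)$ with probability at least $7/8$. The groups are independent, so the same holds for their median with probability $1-e^{-\Omega(J)}$. Adding the bias from Claim~\ref{clm:mean} gives~\eqref{eq:invariant} at $u$. A union bound over all nodes and phases completes the induction. As $R\eta=\alpha$ and $w_R=1$, the output is an $\alpha$-estimate.

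\emph{Rounds.} One call to \Step{} draws all the forests. Each phase consists of creating the tokens, one call to \Step, one query of Lemma~\ref{lem:index}, and a constant number of sums and sorts. It therefore takes $O(1)$ rounds.

\emph{Memory.} The forests occupy $\Ot(RJQ\cdot n\ell)=\Ot(n\lambda\ell^2/\alpha^2)$ words. The loads in each layer sum to $k$. By Claim~\ref{clm:classes}, the mass emitted for one forest is thus at most $\frac32k\ell$. Since $w\ge\lambda$ in every phase, one forest has at most
\[
n\ell+\frac{3k\ell}{2\ell w}\le n\ell+\frac{3k}{2\lambda}
\]
tokens. Multiplying by $JQ$ gives $\Ot((n\lambda\ell^2+k\ell)/\alpha^2)$ tokens per phase, and $\lambda\le2n^{1/r}$. Finally, all numbers in phase $i$ are integer multiples of $Q^{-i}$ of magnitude at most $\poly(n)$. They can be stored exactly in $O(\log^2n)$ bits.
\end{proof}

\section{Step 3: Stitching Walks}\label{sec:stitch}

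We now convert estimates into independent walks, following the budgeting idea of~\cite{LMOS20,KLNT21}. Each node needs some spare copies to absorb random fluctuations. These copies start walks too, and create load of their own. This is why we also need an estimate for the source vector $\ones$.

\begin{result}
\begin{lemma}\label{lem:stitch}
Let $\ell=2^L$ with $L\ge1$, and put $\beta:=1/(4L)$ and $\alpha:=\beta/(L+2)$. Suppose that we have $\alpha$-estimates for $a$ and for $\ones$, where $\|a\|_1=k$. Then we can sample $a(v)$ walks of length $\ell$ from each vertex $v$, all independent, up to total variation distance $1/\poly(n)$. This takes $O(\log\ell)$ rounds, one call to \Step, and total memory $O(m)+\Ot((k+n)\ell)$.
\end{lemma}
\end{result}

\subsection*{Choosing the Number of Copies}

For $0<t<\ell$, let $\len(t)$ be the largest power of two dividing $t$, and let $t^-:=t-\len(t)$. Define $A(0):=\emptyset$ and $A(t):=A(t^-)\cup\{t\}$, so that $|A(t)|\le L$. Let $K:=\lceil C\beta^{-2}\log n\rceil$ for a large constant $C$, and set
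\[
d_t:=aP^t+K\sum_{j\in A(t)}\ones P^{t-j}\qquad(0\le t<\ell).
\]
Then $d_0=a$, and for $t>0$,
\begin{equation}\label{eq:demand}
d_t=d_{t^-}P^{\len(t)}+K\ones .
\end{equation}
Let $\widehat d_t$ be obtained from the definition of $d_t$ by substituting the given estimates. With $\theta:=1+8\beta$, define
\[
b_0(v):=a(v),\qquad b_t(v):=\big\lceil\theta^{|A(t)|}\,\widehat d_t(v)\big\rceil\quad(0<t<\ell).
\]

\begin{claim}\label{clm:budget}
For all $0\le t<\ell$, we have $(1-\beta)\theta^{|A(t)|}d_t\le b_t\le(1+2\beta)\theta^{|A(t)|}d_t$ entrywise. Moreover, $\sum_t\|b_t\|_1=\Ot((k+n)\ell)$.
\end{claim}
\begin{proof}
The inequalities are clear for $t=0$. For $t>0$ we have $d_t(v)\ge K$, and so
\[
|\widehat d_t(v)-d_t(v)|\le\alpha\,(d_t(v)+1+KL)\le\alpha(L+2)\,d_t(v)=\beta\,d_t(v).
\]
Rounding up adds at most $1\le\beta d_t(v)$. The bound on the sum follows from $\theta^L\le e^2$ and $\|d_t\|_1\le k+nKL$.
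\end{proof}

\begin{algbox}
$\Stitch(b)$. \textbf{Output:} $a(v)$ walks of length $\ell$ from each vertex $v$.
\begin{enumerate}
\item Create $b_t(v)$ copies of each node $(v,t)$ with $t<\ell$. Using \Step, give each copy an independent walk of length one from $v$.
\item For $j=0,\dots,L-1$, and \textbf{in parallel} for all $t<\ell$ divisible by $2^{j+1}$:
\begin{enumerate}
\item Each copy in layer $t$ holds a walk of length $2^j$. If this walk ends at $v$, the copy sends a request to the node $(v,t+2^j)$.
\item Sort the requests at each node by the names of their senders, and assign the $i$-th request to the $i$-th copy of the node. Fail if there are too few copies.
\item Each sender appends the walk of its assigned copy to its own. Discard the copies of layer $t+2^j$.
\end{enumerate}
\item Return the walks of the copies in layer $0$.
\end{enumerate}
\end{algbox}

\subsection*{Proof of Lemma~\ref{lem:stitch}}

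\begin{proof}
Consider an ideal version of \Stitch{} that never fails: it answers each excess request with a new independent walk of the required length. We claim that, before iteration $j$ of this version, the copies in layers divisible by $2^j$ hold independent random walks of length $2^j$. This is true for $j=0$. In iteration $j$, the assignment depends only on the walks of the senders, which lie in layers that are even multiples of $2^j$. The assigned copies are distinct and lie in layers that are odd multiples of $2^j$. Conditioned on the senders' walks, the appended walks are thus independent random walks from the correct vertices. This proves the claim, and shows that the ideal version has exactly the desired output distribution.

It remains to bound the probability of an excess request in the ideal version. A node $(v,t)$ with $0<t<\ell$ receives requests only once, from layer $t^-$. Their number is a sum of independent indicators with mean $(b_{t^-}P^{\len(t)})(v)$. By Claim~\ref{clm:budget} and~\eqref{eq:demand}, this mean is at most
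\[
M:=(1+2\beta)\,\theta^{|A(t)|-1}d_t(v),
\]
and $M\ge K$. Since $\beta\le1/4$, we have $(1+\beta)(1+2\beta)\le(1-\beta)\theta$, and therefore $b_t(v)\ge(1+\beta)M$. By the Chernoff bound, the node has too few copies with probability at most $\exp(-\beta^2K/3)$. A union bound over the nodes shows that \Stitch{} agrees with its ideal version with high probability.

We store each edge of a walk as a separate record, labeled by its current owner and its layer. A walk therefore need not fit on one machine. Appending a walk only relabels its records, so their number never exceeds $\sum_t\|b_t\|_1$. Each iteration takes $O(1)$ rounds of sorting and searching.
\end{proof}

\section{Putting the Steps Together}

\begin{proof}[Proof of Theorem~\ref{thm:pagerank}]
Set $\alpha':=\alpha/4$, $a:=\lceil1/\eps\rceil\ones$, $k:=n\lceil1/\eps\rceil$, and $\ell:=\lceil\eps^{-1}\ln(n/(\alpha'\eps))\rceil$. Compute an $\alpha'$-estimate $\hx$ for $a$ by Lemma~\ref{lem:loads}, and return
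\[
\widehat\pi(v):=\frac{\eps}{k}\sum_{t=0}^{\ell}(1-\eps)^t\,\hx(v,t).
\]
By~\eqref{eq:pagerank}, $\pi(v)$ is the corresponding infinite sum of true loads. The terms with $t>\ell$ contribute at most $(1-\eps)^{\ell+1}\le\alpha'\eps/n\le\alpha'\pi(v)$. The error in the other terms is at most
\[
\frac{\eps}{k}\sum_{t=0}^{\ell}(1-\eps)^t\,\alpha'\,(x(v,t)+1)\le\alpha'\pi(v)+\frac{\alpha'}{k}\le2\alpha'\pi(v),
\]
because $1/k\le\eps/n\le\pi(v)$. Evaluating the sum with $O(\log n)$ bits of precision adds at most $\alpha'\pi(v)$. Hence $|\widehat\pi(v)-\pi(v)|\le\alpha\pi(v)$ for every $v$.

The number of rounds is $O(\log\ell+r)=O(\log\log n+\log(1/\eps)+r)$. The memory bound follows from $k=O(n/\eps)$ and $\ell=\Ot(1/\eps)$. For the last assertion, take $r=\lceil\log\log n\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}(i)]
Round $\ell$ up to a power of two, and let $a$ count the start vertices. Apply Lemma~\ref{lem:loads} to $a$ and to $\ones$, with the accuracy $\alpha=\Theta(1/\log^2\ell)$ required by Lemma~\ref{lem:stitch}. Then run \Stitch{} and truncate the walks to the original length. The resource bounds and the error probabilities add.
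\end{proof}

\subsection*{Extension to Almost Linear Dependence on the Length}

The algorithm above works for any Markov chain for which \Step{} can be implemented. We may therefore apply it to a power of $P$, and implement \Step{} by a recursive call.

\begin{proof}[Proof of Theorem~\ref{thm:walks}(ii)]
Let $p:=\lceil1/\gamma\rceil$, and let $B$ be the smallest power of two with $B^p\ge\ell$. Then $2\le B\le2\ell^{1/p}$. We define samplers $\mathcal A_j$ for walks of length $B^j$, starting with $\mathcal A_0:=\Step$.

The sampler $\mathcal A_j$ runs the algorithm of part (i), with $r=p$ and length $B$, on the chain $P^{B^{j-1}}$. It answers each call to \Step{} with the endpoints of walks produced by $\mathcal A_{j-1}$. At the end, it replaces each step of its output by the walk that produced it. The algorithm of part (i) inspects only the endpoints, and it uses each answer at most once in its output. So if $\mathcal A_{j-1}$ is exact, then, given all the endpoints, the inserted walks are independent and have the correct conditional distributions. The whole recursion makes a constant number of calls, so the total variation errors sum to $1/\poly(n)$ and the number of rounds is $O(\log\ell)$.

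A call with $k'$ start vertices makes recursive calls with $\Ot(B(k'+n^{1+1/p}B))$ start vertices. By induction, a call at depth $i$ below $\mathcal A_p$ has $\Ot(B^i(k+n^{1+1/p}B))$ start vertices, and it returns walks of length $B^{p-i}$. Apart from the graph, the total memory is therefore
\[
\Ot\big(B^p(k+n^{1+1/p}B)\big)=\Ot\big(k\ell+(n\ell)^{1+1/p}\big).
\]
Truncating the output of $\mathcal A_p$ to length $\ell$ completes the proof.
\end{proof}

\section{A Constant-Round Algorithm with Mildly Sublinear Memory}\label{sec:mild}

To prove Theorem~\ref{thm:mild}, we only need to accelerate the preprocessing in Lemma~\ref{lem:index}. We do so with the hypercube method for multiway joins~\cite{AU10,BKS13}.

\begin{claim}\label{clm:compose}
Let $n/\polylog(n)\le s\le n$. The composition of $\polylog(n)$ given maps from $V$ to $V$ can be computed in $O(1)$ rounds, with memory $s$ per machine and $n^{1+o(1)}$ in total.
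\end{claim}
\begin{proof}
First consider $B:=\lceil\sqrt{\log n}\rceil$ maps $f_1,\dots,f_B$. Partition $V$ into $g=\polylog(n)$ blocks of size at most $s/(4B)$. For each tuple $(i_1,\dots,i_B)\in[g]^B$, one machine receives the restriction of $f_j$ to block $i_j$, for all $j$. For each vertex $v$, exactly one tuple lists the blocks containing the $B$ successive arguments $v,f_1(v),f_2(f_1(v)),\dots$. The machine of that tuple computes the image of $v$. This takes $O(1)$ rounds on $g^B=n^{o(1)}$ machines.

To compose $\polylog(n)$ maps, apply this procedure along a $B$-ary tree, padding with identity maps. The tree has constant depth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mild}]
Run the algorithm of Theorem~\ref{thm:pagerank} with $r=\lceil2/\gamma\rceil$. Now $\ell=\polylog(n)$, and there are $\Ot(n^{\gamma/2})$ forests. Each forest is a sequence of $\ell$ maps from $V$ to $V$. Apply Claim~\ref{clm:compose} in parallel to every interval of layers in every forest. This lists all pairs consisting of a node and one of its ancestors.

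Counting these pairs by ancestor gives the subtree sizes, and hence the offsets. Summing the offsets over the ancestors of each node gives the preorder numbers. The preprocessing thus takes $O(1)$ rounds and $n^{1+\gamma/2+o(1)}$ memory. By Lemma~\ref{lem:loads}, the rest of the algorithm takes $O(r)=O(1)$ rounds.

In the Congested Clique, each vertex is a processor that knows its outgoing edges, and every pair of processors exchanges $O(\log n)$ bits per round. Take $s=n$ and $\gamma=1/2$. Since $m\le n^2$, there are $O(n)$ machines, and each processor can simulate $O(1)$ of them. In one MPC round, each processor then sends and receives $O(n)$ words. Lenzen's routing algorithm~\cite{Len13} delivers any such set of messages in $O(1)$ rounds.
\end{proof}

\section{A Matching Conditional Lower Bound}\label{sec:lower}

We use the following standard form of the conjecture; see, for example,~\cite{RVW18,GKU19}.

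\begin{conjecture}[One versus two cycles]
For every constant $\delta<1$, a bounded-error MPC algorithm with $\poly(N)$ machines of memory $N^\delta$ needs $\Omega(\log N)$ rounds to distinguish one cycle of length $N$ from two cycles of length $N/2$.
\end{conjecture}

The proof of Theorem~\ref{thm:lower} repeatedly applies a fast algorithm for short paths in order to traverse a long cycle. Arguments of this kind are known for sampling walks~\cite{LMOS20} and for connectivity~\cite{BDELM19}. We give the details to show that approximating the PageRank values is already hard.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given an instance on $N$ vertices, let $X$ be the set of its $2N$ oriented edges. Define a permutation $\sigma$ of $X$ by $\sigma(u,v)=(v,v')$, where $v'$ is the neighbor of $v$ other than $u$. The instance has two cycles if and only if $\sigma^{N/2}$ is the identity.

Suppose that, for some $2\le D\le\poly(N)$, we can compute the first $D$ powers of any permutation of $X$ in $O(T)$ rounds, where $T\ge1$. Apply this in turn to $\sigma,\sigma^D,\sigma^{D^2},\dots$, and compose the powers given by the base-$D$ digits of $N/2$. This computes $\sigma^{N/2}$ in $O(T\log N/\log D)$ rounds. The conjecture therefore rules out $T=o(\log D)$.

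Let $\nu:=(1-\delta)/2$ and $n:=\lceil(8N)^{1/(1-\nu)}\rceil$. Then $n^\delta=O(N^{2\delta/(1+\delta)})$, so the conjecture applies to machines of memory $n^\delta$. Suppose that PageRank can be approximated within a factor $2$ in $T$ rounds on $n$-vertex graphs. Set
\[
D:=\Big\lfloor\min\Big\{n^\nu,\frac{\ln n}{8\eps}\Big\}\Big\rfloor-1 .
\]
For a permutation $\varphi$ of $X$ and an element $e\in X$, build the following graph. It has vertices $(f,t)$ for $f\in X$ and $0\le t\le D$, with an edge from $(f,t)$ to $(\varphi(f),t+1)$ when $t<D$. The vertices of the last layer point to a sink with a self-loop. This uses at most $n/4+1$ vertices. All remaining vertices, of which there are at least $n/2$, point to $(e,0)$.

If $f\ne\varphi^t(e)$, then at most one walk of each length ends at $(f,t)$, and~\eqref{eq:pagerank} gives $\pi(f,t)\le1/n$. On the other hand,
\[
\pi(\varphi^t(e),t)\ge\frac{\eps}{2}(1-\eps)^{D+1}\ge\frac{\eps}{2}\exp(-2\eps(D+1))\ge\frac12n^{-3/4}.
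\]
For large $n$, the largest estimate in layer $t$ thus identifies $\varphi^t(e)$. Run the algorithm for all $e\in X$ in parallel, with $O(\log n)$ parallel repetitions to reduce the error probability. This computes the first $D$ powers of $\varphi$ in $O(T)$ rounds with polynomial total memory. Since $\log D=\Omega(\log\log n+\log(1/\eps))$, the first assertion follows.

For the second assertion, use the graph with edges $f\to\varphi(f)$, padded to $n$ vertices with isolated self-loops. A walk of length $\ell$ from $e$ reveals $\varphi^t(e)$ for all $t\le\ell$, so the same argument applies with $D=\ell$.
\end{proof}

\end{document}
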